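\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\lm}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
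\newcommand{\sm}{\mathsf m}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf Quasi-periodic Euler flows near Couette\\ and other monotone shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that the unforced Euler equation in a two-dimensional periodic channel has time quasi-periodic solutions, with any number of frequencies, arbitrarily close to the Couette flow and to every strictly monotone shear flow. The distance is the $H^s$ norm of the vorticity, for any $s<3/2$. The solutions have Lipschitz vorticity and are nonlinear superpositions of waves with prescribed wave numbers and speeds. They are obtained by straightening the flow on a Cantor family of level curves of the vorticity and applying a Nash--Moser theorem.

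\tableofcontents

\section{Introduction}

We study the motion of an ideal fluid in the channel $\T\times[0,1]$, $\T:=\R/2\pi\Z$, with no external force:
\begin{equation}\label{euler}
\pa_tu+u\cdot\nabla u+\nabla p=0,\qquad \dive u=0,\qquad u_2|_{y=0,1}=0 .
\end{equation}
We write $u=(\pa_y\psi,-\pa_x\psi)$ and call $\Omega:=\Delta\psi$ the vorticity. Every shear flow $(U(y),0)$ is a steady solution. Throughout the paper we fix
\[
U\in C^\infty([0,1]),\qquad U'>0,\qquad I:=[\xi_-,\xi_+]:=[U(0),U(1)] .
\]
The main example is the Couette flow $U(y)=y$. Very regular small perturbations of the Couette flow are damped, while its $H^s$ neighbourhoods with $s<3/2$ contain travelling waves. The question we address is whether these neighbourhoods also contain recurrent motions that are not steady in any moving frame.

Let $\nu\ge1$, let $k=(k_1,\dots,k_\nu)$ be a vector of positive integers, and let $\omega\in\R^\nu$. We look for solutions of the form
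\begin{equation}\label{ansatz}
u(t,x,y)=\mathbf u(kx-\omega t,y),\qquad \mathbf u:\T^\nu\times[0,1]\to\R^2 .
\end{equation}
We assume that the speeds $c_i:=\omega_i/k_i$ lie in the interior of $I$ and that, for some $\gamma_0,\tau_0>0$,
\begin{equation}\label{dioph}
|\omega\cdot\ell|\ge\gamma_0|\ell|^{-\tau_0}\qquad\forall \ell\in\Z^\nu\setminus\{0\}\ \text{ with }\ k\cdot\ell=0 .
\end{equation}
Condition \eqref{dioph} holds for almost every $\omega$. It forces the $c_i$ to be distinct, and for $\nu=2$ it requires nothing else. Our main result is the following.

\begin{theorem}\label{thm1}
Let $U,k,\omega$ be as above, $0\le s<3/2$ and $\delta>0$. There exist nonzero continuous functions $\Psi_1,\dots,\Psi_\nu$ on $[0,1]$ with the following property. For every $a\in(\R\setminus\{0\})^\nu$ and every sufficiently small $\e>0$, equation \eqref{euler} has a solution of the form \eqref{ansatz}, with Lipschitz vorticity, such that
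\begin{equation}\label{close}
\sup_{t\in\R}\Big(\|\Omega(t)-U'\|_{H^s}+\|u(t)-(U,0)\|_{H^{s+1}}\Big)<\delta
\end{equation}
and, uniformly in $(t,x,y)$ as $\e\to0$,
\begin{equation}\label{expansion}
u_2(t,x,y)=\e\sum_{i=1}^\nu a_i\Psi_i(y)\sin(k_ix-\omega_it)+o(\e).
\end{equation}
\end{theorem}

By \eqref{dioph} the map $\ell\mapsto(k\cdot\ell,\omega\cdot\ell)$ is injective on $\Z^\nu$, so \eqref{expansion} shows that all the frequencies $\omega_i$ occur in the solution. In a frame moving with any speed $c$ they become $\omega_i-ck_i$, and at least $\nu-1$ of these are rationally independent. Thus for $\nu\ge2$ the solution is not a travelling wave, and $u_2$ does not decay. We make no spectral assumption on $U$, and no value of $\e$ is excluded. We do not claim that the vorticity is $C^1$ or that the solutions are stable, and we prove nothing for $s\ge3/2$.

\medskip

Theorem \ref{thm1} follows from a statement about the level curves of the vorticity. On functions of $\theta\in\T^\nu$ and $\xi\in I$ we set
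\[
\pa_t:=-\omega\cdot\pa_\theta,\qquad D:=k\cdot\pa_\theta,\qquad L:=\pa_t+\xi D .
\]
On $\theta=kx-\omega t$ the first two operators are the derivatives in $t$ and $x$. Let $g$ be a positive Lipschitz function on $I$ with $\int_I1/g=1$, and let $Y_g(\xi):=\int_{\xi_-}^\xi1/g$. Then $Y_g^{-1}$ is a shear flow whose vorticity is $g(\xi)$ where its velocity is $\xi$. The flow $U$ corresponds to $g_U:=U'\circ U^{-1}$. Given a small $W=W(\theta,\xi)\in\R^2$ vanishing for $\xi=\xi_\pm$, the map
\begin{equation}\label{X}
X:=\big(x+W_1,\ Y_g(\xi)+W_2\big),\qquad\theta=kx-\omega t,
\end{equation}
parametrizes the channel by $(x,\xi)\in\T\times I$ at each time. Let $u$ be the divergence free field, tangent to the walls, with vorticity $g(\xi)$ at the point $X(x,\xi)$ and with flux $\int_I\xi/g$. If $g'$ vanishes outside a compact set $K$, it is enough to solve
\begin{equation}\label{fronts}
LX=u\circ X\qquad\text{for }\xi\in K .
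\end{equation}
This says that the curve with label $\xi\in K$ moves with the fluid, and that the motion on it is the rotation with speed $\xi$.

\begin{theorem}\label{thm2}
Let $1<s<3/2$ and $\delta>0$. There exist a compact set $K$ in the interior of $I$ and a smooth family of positive functions $g_\lm\in\Lip(I)\cap H^s(I)$, for $\lm$ near $0\in\R^\nu$, such that
\[
\|g_0-g_U\|_{H^s}<\delta,\qquad\int_I1/g_\lm=1,\qquad g_\lm'=0\ \text{ a.e.\ outside }K,
\]
and the following holds. For every $a\in(\R\setminus\{0\})^\nu$ and all small $\e$, equation \eqref{fronts} has a solution with $g=g_{\lm_\e}$ and $W=\e w_\e$. As $\e\to0$, $\lm_\e\to0$ and $w_\e$ converges in $C^\infty(\T^\nu;\Lip(I))$ to the linear wave $w^0$ defined in \eqref{w0}.
\end{theorem}

\noindent\emph{Related literature: the dynamics near shear flows.}
Nonlinear inviscid damping in Gevrey classes was proved by Bedrossian and Masmoudi \cite{BeM} for the Couette flow. Ionescu and Jia \cite{IJ} and Masmoudi and Zhao \cite{MZ} extended it to classes of stable monotone flows in the channel. In the other direction, Lin and Zeng \cite{LZ} found non-parallel steady flows in every $H^s$ neighbourhood of the Couette vorticity for $s<3/2$. They also showed that small neighbourhoods with $s>3/2$ contain no non-parallel travelling wave. Castro and Lear \cite{CL} constructed travelling waves for $s<3/2$, and Sinambela and Zhao \cite{SZ} studied the corresponding bifurcation near other monotone flows. Franzoi, Masmoudi and Montalto \cite{FMM} obtained steady flows near Couette that are quasi-periodic in $x$. These four works are the closest to ours, and all their coherent structures are steady in a suitable frame. As far as we know, no non-rigid periodic or quasi-periodic solution was known in these neighbourhoods. For the role of such orbits in the long time dynamics of ideal fluids, see \cite{DE}.

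\medskip

\noindent\emph{Related literature: quasi-periodic Euler flows.}
Baldi and Montalto \cite{BM} constructed quasi-periodic solutions of the forced Euler equation on $\T^3$ near constant Diophantine fields. For the unforced equation, the solutions of \cite{CF,EPT} are obtained by gluing compactly supported vortices that do not interact. KAM theory has produced quasi-periodic vortex patches, see for instance \cite{BHM,HHR}. Franzoi and Roulley \cite{FR} recently obtained quasi-periodic electron layers, which are the kinetic analogue of patches. These KAM results concern finitely many interfaces, across which the transported quantity jumps. A vorticity close to $U'$ in $H^s$ with $s\ge1/2$ has no jumps, and this leads us to a continuum of interfaces.

\subsection{Description of the strategy}

We start from the idea of \cite{BM}, see also \cite{FGMP}. One conjugates the transport part of the linearized Euler operator to a constant Diophantine vector field, uses reversibility to remove the averages that would obstruct its inversion, and then treats the nonlocal part in the new coordinates. Near a shear flow there is no single vector field to straighten. The speed $\xi$ ranges over an interval, and $L$ is resonant on the dense set of speeds
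\begin{equation}\label{cl}
c_\ell:=\frac{\omega\cdot\ell}{k\cdot\ell},\qquad\ell\in\Z^\nu,\quad k\cdot\ell\ne0 .
\end{equation}
We proceed as follows.

\begin{itemize}
\item {\bf Reduction of the transport term.} We take the vorticity constant near every $c_\ell$, and straighten the flow on all the remaining level curves at once. The straightening map is the unknown $X$. In the linearized equation the transport operator is then exactly $L$, and the variable coefficients move into the Laplacian. The frame we use is that of \cite{LGJV}.

\item {\bf Choice of the shear flow.} The nonlocal part becomes a Rayleigh operator with potential $g'(\xi)/(\xi-c_\ell)$. Cutting gaps out of the support of $g'$ would make the Cauchy transform of $g'$ unbounded near their endpoints, and could create infinitely many neutral modes. We instead construct $g'$, supported on a Cantor set, so that its Cauchy transform is bounded on the gaps and takes nearly prescribed values there. The building block is the function used by Pommerenke \cite{P} to compute the analytic capacity of subsets of the line. A local modification as in \cite{LZ} creates the $\nu$ waves we want, and there are no other neutral modes. This step replaces the reducibility scheme and the Melnikov conditions of \cite{BM}.

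\item {\bf Approximate inversion.} The small divisors that remain come from slow modulations of the $\nu$ waves. We correct the phases by functions of time and use an identity that expresses conservation of wave action. This adapts the approximate inverse of Zehnder \cite{Z} and the isotropy argument of Berti and Bolle \cite{BB}. Hamilton's implicit function theorem \cite{H} then applies.
\end{itemize}

\section{Function spaces and linear operators}

\noindent{\bf Notations.} We set $\la\ell\ra:=\max\{1,|\ell|\}$ and $\pa_i:=\pa_{\theta_i}$, and we write $\la f\ra$ for the average over $\T^\nu$. The words even and odd refer to $\theta\mapsto-\theta$. The projector on the Fourier modes with $k\cdot\ell=0$ is $\Pi_0$. It satisfies $\Pi_0D=0$ and $\Pi_0L=\pa_t\Pi_0$, and we call the elements of its range \emph{functions of time}. By \eqref{dioph}, $\pa_t^{-1}$ is defined on them with a finite loss of derivatives; we let it vanish on constants. For vectors in $\R^2$, $v\wedge v':=v_1v_2'-v_2v_1'$. The Cauchy transform is $\mC\mu(c):=\mathrm{p.v.}\int\mu(\xi)(\xi-c)^{-1}d\xi$.

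\subsection{Tame maps}

For a Banach space $\mathfrak B$ we grade $C^\infty(\mathfrak B):=C^\infty(\T^\nu;\mathfrak B)$ by the norms $|f|_n:=\sum_\ell\la\ell\ra^n\|\hat f(\ell)\|_{\mathfrak B}$. Grouping the modes with $e^n\le\la\ell\ra<e^{n+1}$ shows that this is a tame Fr\'echet space in the sense of \cite{H}. The $C^n$ norms, and the Sobolev norms when $\mathfrak B$ is a Hilbert space, give tamely equivalent gradings. We use freely that products, reciprocals of functions bounded away from zero, and compositions of smooth tame maps are smooth tame.

\begin{theorem}[Hamilton \cite{H}, Theorems II.3.1.1 and III.3.3.1]\label{ham}
$(i)$ If a smooth tame family of invertible linear maps has a continuous and tame family of inverses, then the family of inverses is smooth tame.

$(ii)$ Let $\mF(\e,z)$ be a smooth tame map between tame spaces, defined near $(0,z_0)$, with $\mF(0,z_0)=0$. Assume that near $(0,z_0)$ there are smooth tame maps $V(\e,z)f$, linear in $f$, and $Q(\e,z)\{f',f\}$, bilinear in $(f',f)$, such that
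\[
\pa_z\mF(\e,z)\,V(\e,z)f=f+Q(\e,z)\{\mF(\e,z),f\}.
\]
Then, for every neighbourhood of $z_0$ and all sufficiently small $\e$, the equation $\mF(\e,z)=0$ has a solution in that neighbourhood.
\end{theorem}

By a \emph{Fourier space} we mean a Hilbert sum $\bigoplus_{\ell\in\Z^\nu}H_\ell$, or its subspace of real, real even or real odd elements. Its smooth elements are graded by $\|\la\ell\ra^nx\|$. A family $\mT(\mathsf p)$ of operators between Fourier spaces, with $\mathsf p$ in an open subset of a tame space, is \emph{elementary} if it is a finite sum of compositions of
\begin{itemize}
\item bounded operator-valued Fourier multipliers that do not depend on $\mathsf p$;
\item multiplications $L^2(\T^\nu;H_1)\to L^2(\T^\nu;H_2)$ by functions $c(\mathsf p)\in C^\infty(\mathcal B(H_1,H_2))$ that are smooth tame in $\mathsf p$.
\end{itemize}

\begin{lemma}\label{inverse}
If $\mT$ is elementary and $\mT(\mathsf p_0)$ is an isomorphism of Hilbert spaces, then for $\mathsf p$ near $\mathsf p_0$ the operator $\mT(\mathsf p)$ is invertible on smooth elements, and the inverse is smooth tame.
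\end{lemma}

\begin{proof}
The family is continuous in operator norm, so $\mT(\mathsf p)^{-1}$ is uniformly bounded near $\mathsf p_0$. Let $\Lambda$ be the multiplier $\min\{\la\ell\ra,N\}$. For $n\ge1$, uniformly in $N$,
\[
|\Lambda(\ell)^n-\Lambda(\ell')^n|\le C_n\big(\la\ell-\ell'\ra\Lambda(\ell')^{n-1}+\la\ell-\ell'\ra^n\big).
\]
Young's inequality gives $\|[\Lambda^n,c]x\|\le C_n(|c|_1\|\Lambda^{n-1}x\|+|c|_n\|x\|)$, and $\Lambda$ commutes with multipliers. Hence, locally in $\mathsf p$ and for a fixed $d$,
\[
\|\Lambda^nx\|\le C\|\mT\Lambda^nx\|\le C\|\Lambda^n\mT x\|+C_n\|\Lambda^{n-1}x\|+C_n(1+|\mathsf p|_{n+d})\|x\| .
\]
We absorb the middle term by interpolation and let $N\to\infty$. This gives a tame estimate for $\mT^{-1}$. Continuity follows from the resolvent identity, and Theorem \ref{ham}-$(i)$ concludes the proof.
\end{proof}

\subsection{The Rayleigh operator}

For a positive $g\in H^1(I)$, $c\in I$ and $\Gamma\in\R$, consider on $H^1_0(I)$ the form
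\begin{equation}\label{form}
Q(\chi):=\int_Ig\,\chi'^2+\int_Ig'(\xi)\,\frac{\chi(\xi)^2-\chi(c)^2}{\xi-c}\,d\xi+\Gamma\chi(c)^2 .
\end{equation}
Hardy's inequality bounds the difference quotient in $L^2$ by $2\|(\chi^2)'\|_{L^2}$. So the last two terms are at most
\begin{equation}\label{hardy}
C(\|g'\|_{L^2}+|\Gamma|)\,\|\chi\|_{L^2}^{1/2}\|\chi'\|_{L^2}^{3/2}
\end{equation}
in absolute value, uniformly in $c$. Therefore $Q$ has discrete spectrum relative to $N(\chi):=\int\chi^2/g$. Its lowest eigenvalue $\sE(g,c,\Gamma)$ is locally Lipschitz in $(g,\Gamma)\in H^1\times\R$, uniformly in $c$.

\begin{lemma}\label{rayleigh}
$(i)$ If $\chi(c)=0$, then $Q(\chi)\ge0$. Hence the second eigenvalue is nonnegative. Where $\sE<0$, it is simple, smooth in $(g,\Gamma)$, and $\pa_\Gamma\sE>0$.

$(ii)$ Let $S$ be a compact subset of the interior of $I$. There is $\Gamma_*$ such that $\sE(g,c,\Gamma)\ge-1/4$ for $c\in S$ and $\Gamma\ge\Gamma_*$. Moreover $\sE\to-\infty$ as $\Gamma\to-\infty$, for each $c\in S$.
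\end{lemma}

\begin{proof}
$(i)$ By density we may assume that $\chi$ vanishes near $c$. With $\chi=(\xi-c)\phi$, an integration by parts gives
\begin{equation}\label{ground}
\int g\chi'^2+\int\frac{g'\chi^2}{\xi-c}=\int g\,(\xi-c)^2\phi'^2\ge0 .
\end{equation}
A normalized eigenfunction $\psi$ with negative eigenvalue therefore has $\pa_\Gamma\sE=\psi(c)^2>0$.

$(ii)$ Take first $\Gamma=0$. On $\{\chi(c)=0\}$, a convex combination of $(i)$ and of the lower bound given by \eqref{hardy} yields $Q+N/4\ge\kappa\|\chi'\|^2_{L^2}$ with $\kappa>0$. Fix $\phi\in H^1_0$ equal to $1$ on $S$ and write $\chi=\chi_0+\chi(c)\phi$. By Cauchy--Schwarz, $Q(\chi)+N(\chi)/4\ge-\Gamma_*\chi(c)^2$ for some $\Gamma_*$. For the last claim, test $Q$ on $\phi$.
\end{proof}

Now let $\mu:=g'$, extended by zero, vanish near a point $c\in\R$. The Rayleigh operator is
\[
\mR_{j,c}\chi:=-(g\chi')'+\frac{j^2}{g}\chi+\frac{\mu}{\xi-c}\chi,\qquad\mR_{j,c}:H^1_0(I)\to H^{-1}(I).
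\]
We denote by $E(c)=E(c;g)$ the lowest eigenvalue of $\mR_{0,c}$ relative to $N$. For $c\in I$ we have $E(c)=\sE(g,c,\mC\mu(c))$. For $c$ outside the interior of $I$, \eqref{ground} gives $E(c)\ge0$. For $j\ne0$, the operator $\mR_{j,c}$ has a kernel if and only if $E(c)=-j^2$. When $E(c)<0$, with eigenfunction $\psi$ normalized by $N(\psi)=1$,
\begin{equation}\label{Eprime}
E'(c)=\int\frac{\mu\,\psi^2}{(\xi-c)^2}\,d\xi .
\end{equation}

\section{Choice of the shear flow}

Fix $1<s<3/2$ and $\tau>\max\{3\nu+2,\ \nu/(3-2s)\}$. For $\gamma>0$ and $\sigma_0>0$ define
\begin{align*}
\mO&:=\bigcup_{k\cdot\ell\ne0}\big(c_\ell-\gamma\la\ell\ra^{-\tau},\ c_\ell+\gamma\la\ell\ra^{-\tau}\big),\\
\Sigma(\sigma_0)&:=\big\{\pm\mathbf e_i+m:\ 1\le i\le\nu,\ m\in\Z^\nu,\ k\cdot m=0,\ |\omega\cdot m|<\sigma_0\big\},
\end{align*}
where $\mathbf e_i$ is the standard basis of $\Z^\nu$. Note that $c_i=c_{\mathbf e_i}\in\mO$.

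\begin{proposition}\label{shear}
For every $\delta>0$ there exist $\gamma>0$, a compact set $K$ in the interior of $I$ and disjoint from $\mO$, a finite dimensional space $\mathfrak G\subset\Lip(I)\cap H^s(I)$, and a smooth map $\lm\mapsto g_\lm\in\mathfrak G$ defined near $0\in\R^\nu$, with the following properties.
\begin{itemize}
\item[$(i)$] $g_\lm>0$, $\int_I1/g_\lm=1$ and $\|g_0-g_U\|_{H^s}<\delta$.
\item[$(ii)$] The derivative $\mu$ of any element of $\mathfrak G$ vanishes a.e.\ outside $K$, and $\sup_\ell|\mC\mu(c_\ell)|<\infty$.
\item[$(iii)$] $E(c_i;g_\lm)=-k_i^2+\lm_i$ and $E'(c_i;g_0)\ne0$ for $i=1,\dots,\nu$.
\item[$(iv)$] For every $\sigma_0>0$, the numbers $|E(c_\ell;g_0)+(k\cdot\ell)^2|$ with $k\cdot\ell\ne0$ and $\ell\notin\Sigma(\sigma_0)$ are bounded away from zero.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Step 1: flattening.} Let $\vartheta$ be a cutoff function equal to $1$ near $0$. For $c\in I$, the function $\vartheta((\xi-c)/\varrho)\,(g_U(c)-g_U(\xi))$ is $O(\varrho^{3/2-s})$ in $H^s$. We add such terms to $g_U$ and multiply by a constant close to $1$. This gives a smooth positive $g^*$, as close to $g_U$ as we wish, which is constant near each of $\xi_\pm,c_1,\dots,c_\nu$ and has $\int1/g^*=1$.

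\smallskip

\noindent{\sc Step 2: creation of the neutral modes.} Take $\vartheta_0,\vartheta_1\in C_c^\infty(-1,1)$, both constant near $0$, with $\vartheta_0$ even, $\vartheta_1$ odd, and
\[
\int\frac{\vartheta_0'(y)}{y}\,dy=1,\qquad\int\frac{\vartheta_1'(y)}{y^2}\,dy=1 .
\]
Let $\phi\ge0$ be a nonzero smooth function supported away from $\xi_\pm$ and the $c_i$. For $\alpha\in\R^{\nu+1}$ set
\[
g^\varrho_\alpha:=g^*+\alpha_0\phi+\varrho\sum_{i=1}^\nu(\alpha_i\vartheta_0+\vartheta_1)\Big(\frac{\xi-c_i}{\varrho}\Big),\qquad
\Phi(g):=\Big(\int_I\frac1g,\ E(c_1;g),\dots,E(c_\nu;g)\Big).
\]
As $\varrho\to0$, $g^\varrho_\alpha\to g^*+\alpha_0\phi$ in $H^s$, and the Cauchy transform of its derivative at $c_i$ tends to $\mC[(g^*+\alpha_0\phi)'](c_i)+\alpha_i$. Both quantities are affine in $\alpha$. So $\Phi(g^\varrho_\alpha)$ converges to a map $\Phi^*(\alpha)$, locally in $C^1$ on the set where the eigenvalues are negative.

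By Lemma \ref{rayleigh} there is $\alpha^*$, with $\alpha_0^*=0$, such that $\Phi^*(\alpha^*)=(1,-k_1^2,\dots,-k_\nu^2)$. The Jacobian matrix of $\Phi^*$ at $\alpha^*$ is triangular with nonzero diagonal. Hence for small $\varrho$ there is $\alpha^\varrho\to\alpha^*$ at which $\Phi(g_\alpha^\varrho)$ takes the same value and has an invertible Jacobian. The normalized eigenfunction at $c_i$ converges uniformly to some $\psi_i^*$ with $\psi^*_i(c_i)\ne0$. By \eqref{Eprime} and the parity of $\vartheta_0$, we get $\varrho E'(c_i)\to\psi_i^*(c_i)^2>0$.

We fix such a small $\varrho$ and set
\[
\bar g:=g^\varrho_{\alpha^\varrho},\qquad\bar E:=E(\cdot\,;\bar g),\qquad q_\alpha:=(g_\alpha^\varrho)',\qquad p_\alpha:=\mC q_\alpha .
\]

\noindent{\sc Step 3: opening the gaps.} Call $e\in\R$ \emph{good} if $\inf_\ell\la\ell\ra^{\nu+1}|e-c_\ell|>0$. Almost every point is good. Choose disjoint short closed intervals $P_1,\dots,P_\nu,P_-,P_+\subset I$, on which all the $q_\alpha$ vanish and whose endpoints other than $\xi_\pm$ are good, such that
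\begin{itemize}
\item $c_i$ is interior to $P_i$, and on $P_i$ we have $\bar E'\ne0$ and $|\bar E+k_i^2|\le1/4$;
\item $\xi_\pm\in P_\pm$, and $\bar E\ge-1/4$ on $P_\pm$.
\end{itemize}
The second condition can be met because $\bar E(\xi_\pm)\ge0$. Let $S$ be the closure of the rest of $I$, let $K:=S\setminus\mO$, and let $\Gamma_*$ be given by Lemma \ref{rayleigh}-$(ii)$ for $\bar g$ and $S$.

On the strip $0\le\im Z\le\pi$ consider the functions
\[
\zeta(Z):=\tanh\frac{\ii\pi-Z}{4},\qquad\sm(Z):=\Big(\frac{1-\zeta(Z)^2}{2}\Big)^N .
\]
They are holomorphic, Lipschitz and bounded by $1$, with $\zeta(0)=\ii$ and $\sm(0)=1$. On the line $\im Z=\pi$ both are real and $0<\sm\le2^{-N}$. Let $Z(\xi)$ be the boundary value from above of $\int_{\mO}(t-z)^{-1}dt$, so that $\im Z=\pi\mathbf 1_{\mO}$. For a good point $e$ put $\zeta_e:=\zeta(Z-Z(e))$ and $\sm_e:=\sm(Z-Z(e))$.

By a partition of unity, $\mathbf 1_S=\sum_n\phi_n\mathbf 1_{J_n}$ almost everywhere. Here the sum is finite, $0\le\phi_n\in C_c^\infty(\R)$, and $J_n$ is a half-line with a good endpoint $e_n$. Take a good point $e<\xi_-$ and define
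\begin{equation}\label{mu}
\mu_\alpha:=q_\alpha\im(\zeta_e\sm_e)+\frac1\pi\sum_n\phi_n\mathbf 1_{J_n}(\Gamma_*+1-p_\alpha)\im(1-\sm_{e_n}),\qquad
\tilde g_\alpha(\xi):=g^\varrho_\alpha(\xi_-)+\int_{\xi_-}^\xi\mu_\alpha .
\end{equation}
The function $\mu_\alpha$ is bounded, affine in $\alpha$, and zero a.e.\ outside $K$. We apply Lemma \ref{cauchy} with $\Theta=\zeta\sm-\ii$ and with $\Theta=1-\sm$. For fixed $N$ and $\gamma\to0$ it gives $\tilde g_\alpha\to g^\varrho_\alpha$ in $H^s$ and, uniformly on $\mO$,
\begin{equation}\label{Cmu}
\mC\mu_\alpha=p_\alpha+\pi q_\alpha\zeta_e\sm_e+\sum_n\phi_n\mathbf 1_{J_n}(\Gamma_*+1-p_\alpha)(1-\sm_{e_n})+o(1).
\end{equation}
Outside $S$ the right-hand side is $p_\alpha+o(1)$. On $S\cap\mO$ it is $\Gamma_*+1+O(2^{-N})+o(1)$. We fix $N$ so that the term $O(2^{-N})$ is at most $1/2$ for $\alpha$ near $\alpha^\varrho$.

\smallskip

\noindent{\sc Step 4: conclusion.} As $\gamma\to0$, $\Phi(\tilde g_\alpha)\to\Phi(g^\varrho_\alpha)$ in $C^1$ near $\alpha^\varrho$. For small $\gamma$, the inverse function theorem gives a smooth map $\alpha(\lm)$ with
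\[
\Phi(\tilde g_{\alpha(\lm)})=(1,-k_1^2+\lm_1,\dots,-k_\nu^2+\lm_\nu),
\]
and $\alpha(0)\to\alpha^\varrho$ as $\gamma\to0$. Let $g_\lm:=\tilde g_{\alpha(\lm)}$, and let $\mathfrak G$ be the span of the $\tilde g_\alpha$. Then $(i)$ holds, and $(ii)$ follows from \eqref{Cmu}.

Write $E:=E(\cdot\,;g_0)$. By \eqref{Cmu} and the Lipschitz property of $\sE$, for small $\gamma$ we have $E\ge-1/2$ on $\mO\setminus(P_1\cup\dots\cup P_\nu)$. For the same reason $E\to\bar E$ uniformly on $\mO\cap P_i$. The convergence is $C^1$ on compact subsets of the interior of $P_i$, because $g_0'$ and $\bar g'$ vanish on $P_i$ and $g_0'\to\bar g'$ in $L^2$. This proves $(iii)$. Since $E(c_i)=-k_i^2$, it also gives, for some $\kappa>0$,
\[
\kappa|c-c_i|\le|E(c)+k_i^2|\le1/2\qquad\forall c\in\mO\cap P_i .
\]
Consequently $|E(c_\ell)+(k\cdot\ell)^2|\ge1/2$ unless $c_\ell\in P_i$ and $|k\cdot\ell|=k_i$ for some $i$. In that case $\ell=\pm\mathbf e_i+m$ with $k\cdot m=0$, and $|c_\ell-c_i|=|\omega\cdot m|/k_i$. This proves $(iv)$.
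\end{proof}

From now on $K$ and $g_\lm$ are fixed, and $\mu:=g_\lm'$. We denote by $\psi_i$ a generator of the kernel of $\mR_{k_i,c_i}$ for $\lm=0$, with $N(\psi_i)=1$. Since $\mu$ is bounded and vanishes near $c_i$, the derivative $\psi_i'$ is Lipschitz.

\section{The nonlinear operator}

Let $\mA:=C^\infty(\Lip(I))$ and $\mA_K:=C^\infty(\Lip(K))$. When needed, we extend functions from $K$ to $I$ by making them zero at $\xi_\pm$ and affine on each component of $I\setminus K$. This extension is linear and bounded.

On $K$, the symbol $\ii\ell\cdot(k\xi-\omega)$ of $L$ has modulus at least $\gamma\la\ell\ra^{-\tau}$ if $k\cdot\ell\ne0$. If $k\cdot\ell=0$ we use \eqref{dioph}. So $L^{-1}$, defined as zero on the average, is a tame operator on $\mA_K$ and on $C^\infty(L^2(K))$. We set $\sM:=L^{-1}D$. This is the symmetric multiplier $(\xi-c_\ell)^{-1}$ on the modes with $k\cdot\ell\ne0$, and it vanishes on the others. By \eqref{hardy} and Proposition \ref{shear}-$(ii)$, it loses no derivatives in $\theta$ when multiplied by $\mu$:
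\begin{equation}\label{key}
\mu\sM:L^2(\T^\nu;H^1_0(I))\to L^2(\T^\nu;H^{-1}(I))\quad\text{is bounded.}
\end{equation}
Moreover $\mu\sM$ is a finite combination of fixed bounded multipliers, with coefficients smooth in $\lm$.

Let $W\in\mA^2$ be small and vanish at $\xi_\pm$, and let $X$ be given by \eqref{X} with $g=g_\lm$. We write $DX=(1+DW_1,DW_2)$ and $LX=(\xi,0)+LW$. At each time, $X$ is a bi-Lipschitz homeomorphism of $\T\times I$ onto the channel. Set $\nabla:=(D,\pa_\xi)$, $J:=DX\wedge\pa_\xi X$, and
\[
A:=\frac1J\begin{pmatrix}|\pa_\xi X|^2&-DX\cdot\pa_\xi X\\-DX\cdot\pa_\xi X&|DX|^2\end{pmatrix},\qquad
\mP\chi:=-\dive(A\nabla\chi),\qquad
\mV\chi:=\frac{\pa_\xi\chi\,DX-D\chi\,\pa_\xi X}{J}.
\]
If $\chi=\psi\circ X$, then $\mP\chi=-J(\Delta\psi)\circ X$ and $\mV\chi=(\pa_y\psi,-\pa_x\psi)\circ X$. In addition,
\begin{equation}\label{comp}
DX\wedge\mV\chi=-D\chi,\qquad DX\cdot\mV\chi=(A\nabla\chi)_2 .
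\end{equation}
Let $\mH$ be the Fourier space with $H_\ell=H^1_0(I)$ and norm $\|\chi'\|^2_{L^2}+(k\cdot\ell)^2\|\chi\|^2_{L^2}$, and let $\mH'$ be its dual. The family $\mP:\mH\to\mH'$ is elementary and coercive. By Lemma \ref{inverse}, $\mP^{-1}$ is smooth tame.

\begin{lemma}\label{reg}
Let $\chi\in C^\infty(H^1(I))$ and $\mP\chi=h$. If $h\in C^\infty(L^2)$, then $\chi\in\mA$ and $\mV\chi\in C^\infty(H^1)$. If $h\in C^\infty(L^\infty)$, then $\mV\chi\in\mA$. If $\chi$ and $h$ are smooth tame functions of $(\lm,W)$ and of other parameters, then so are $\chi$ and $\mV\chi$ in these better spaces.
\end{lemma}

\begin{proof}
The equation reads $\pa_\xi(A\nabla\chi)_2=-h-D(A\nabla\chi)_1$. If $h\in C^\infty(L^2)$, it gives $(A\nabla\chi)_2\in C^\infty(H^1)\subset C^\infty(L^\infty)$. Since $D\chi\in C^\infty(L^\infty)$, we get $\pa_\xi\chi\in C^\infty(L^\infty)$, that is $\chi\in\mA$. If $h\in C^\infty(L^\infty)$, the equation now gives $(A\nabla\chi)_2\in\mA$. In both cases $\mV\chi$ is recovered from \eqref{comp}, because $DX\in\mA^2$. Each step is a product, a quotient, a derivative in $\theta$ or an integration in $\xi$, hence smooth tame.
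\end{proof}

Let $\tilde\psi$ solve $\mP\tilde\psi=-Jg_\lm$, with $\tilde\psi=0$ at $\xi_-$ and $\tilde\psi=\int\xi/g_\lm$ at $\xi_+$. Then $v:=\mV\tilde\psi=u\circ X$ is a smooth tame function of $(\lm,W)$ with values in $\mA^2$. The same holds for the Jacobian matrix $B:=(\pa_bu_a)_{a,b}\circ X$, because it is determined algebraically by
\begin{equation}\label{B}
B\,DX=Dv,\qquad\operatorname{tr}B=0,\qquad B_{12}-B_{21}=g_\lm .
\end{equation}
In particular $u$ is $C^{1,1}$. We define
\[
\mG(\lm,W):=(LX-v)|_K\in\mA_K^2,\qquad
\mF(\e,\lm,w):=\int_0^1\pa_W\mG(\lm,t\e w)[w]\,dt .
\]
For $W=0$ we have $v=(\xi,0)$, so $\mG(\lm,0)=0$. Therefore
\[
\mG(\lm,\e w)=\e\mF(\e,\lm,w),\qquad\pa_w\mF(\e,\lm,w)=\pa_W\mG(\lm,\e w).
\]
The map $\mF$ is smooth tame and commutes with the translations of $\theta$. It is also reversible: it maps
\[
\mathcal W:=\{w\in\mA^2:\ w_1\text{ odd},\ w_2\text{ even},\ w|_{\xi=\xi_\pm}=0\}\quad\text{into}\quad
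\mathcal Y:=\{f\in\mA_K^2:\ f_1\text{ even},\ f_2\text{ odd}\}.
\]

\section{The linearized operator: reduction of the transport term}

For a vector $f$ we set $f^{\rm n}:=DX\wedge f$ and $f^{\rm t}:=f_1/DX_1$. These two components determine $f$. We also set $T:=B_{12}/(DX_1)^2\in\mA$.

\begin{proposition}\label{lin}
Let $\widehat W\in\mA^2$ vanish at $\xi_\pm$. Set $\eta:=\widehat W^{\rm t}$, $b:=\widehat W^{\rm n}$ and $\chi:=\mP^{-1}(\mu b)$. Then $\pa_Wv[\widehat W]=B\widehat W+\mV\chi$ and, on $K$,
\begin{align}
(\pa_W\mG[\widehat W])^{\rm n}&=Lb+D\chi-D\mG\wedge\widehat W,\label{N}\\
(\pa_W\mG[\widehat W])^{\rm t}&=L\eta-Tb-(\mV\chi)^{\rm t}+\eta\,(D\mG)^{\rm t}.\label{T}
\end{align}
\end{proposition}

\begin{proof}
Fix the time. Let $\Omega_\epsilon$ and $\psi_\epsilon$ be the vorticity and the stream function associated with $X+\epsilon\widehat W$. We have $\Omega_\epsilon=g_\lm(\xi_+)-\int\mu(\xi)\mathbf 1_{\mathcal D_{\epsilon,\xi}}d\xi$, where $\mathcal D_{\epsilon,\xi}$ is the region below the curve with label $\xi$. For a test function $\phi$ it follows that
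\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\int\Omega_\epsilon\phi=-\iint\mu\,b\,\phi(X)\,dx\,d\xi .
\]
The difference quotients of $\Omega_\epsilon$ are bounded in $L^\infty$, so they converge weakly$^*$. The inverse of the Dirichlet Laplacian is compact from $L^\infty$ to $C^1$. Hence $\psi_\epsilon$ is differentiable in $C^1$ at $\epsilon=0$, and its derivative composed with $X$ is $\chi$. The chain rule gives the formula for $\pa_Wv$, and so
\[
\pa_W\mG[\widehat W]=L\widehat W-B\widehat W-\mV\chi,\qquad D\mG=L\,DX-B\,DX .
\]
Since $\operatorname{tr}B=0$, we have $B\,DX\wedge\widehat W+DX\wedge B\widehat W=0$. Together with \eqref{comp}, this gives \eqref{N}. For \eqref{T}, write $\widehat W=\eta\,DX+(0,b/DX_1)$ and take the first component.
\end{proof}

At $\e=0$, $\lm=0$ we have
\begin{equation}\label{base}
DX=(1,0),\qquad A=\operatorname{diag}(1/g_0,g_0),\qquad T=g_0,\qquad(\mV\chi)^{\rm t}=g_0\pa_\xi\chi .
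\end{equation}
Given $a\in(\R\setminus\{0\})^\nu$, we define on $K$, and then extend to $I$,
\begin{equation}\label{w0}
\chi^0:=\sum_ia_i\psi_i\cos\theta_i,\qquad w^0_2:=-\sM\chi^0,\qquad w^0_1:=L^{-1}\big(g_0w_2^0+g_0\pa_\xi\chi^0\big).
\end{equation}
Then $w^0\in\mathcal W$. The equations $\mR_{k_i,c_i}\psi_i=0$ say that $\mP\chi^0=\mu w_2^0$. By Proposition \ref{lin}, $\mF$ vanishes at $\mathsf p_0:=(0,0,w^0)$.

\medskip

Now let $\mathsf p=(\e,\lm,w)$ be close to $\mathsf p_0$. We write $O(\mF)$ for a term of the form $Q(\mathsf p)[\mF(\mathsf p)]$, with $Q$ smooth tame and linear in its last argument. The translations of $\theta$ provide $\nu$ approximate solutions of the linearized equation. Set
\[
b_i:=(\pa_iw)^{\rm n},\qquad\chi_i:=\mP^{-1}(\mu b_i),\qquad S_i:=-L^{-1}\chi_i .
\]
The functions $b_i,\chi_i$ are odd, and $S_i\in\mA_K$ is even.

\begin{lemma}\label{transl}
$(i)$ If $\varphi$ is a function of time, then $\pa_w\mF[\varphi\,\pa_iw]=(\pa_t\varphi)\,\pa_iw+\varphi\,\pa_i\mF$.

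$(ii)$ $DS_i-b_i=O(\mF)$ on $K$.

$(iii)$ $Y_{ij}:=\int\Pi_0(S_i\,DS_j)\,\mu\,d\xi=O(\mF)$.
\end{lemma}

\begin{proof}
Translation invariance gives $\pa_w\mF[\pa_iw]=\pa_i\mF$. The operator $\pa_Wv$ commutes with multiplication by functions of time, and $(i)$ follows. By \eqref{N} we have $Lb_i+D\chi_i=O(\mF)$. Since $b_i$ is odd, applying $L^{-1}$ gives $(ii)$. Finally,
\[
\pa_tY_{ij}=\int\Pi_0\big(\chi_jDS_i-\chi_iDS_j\big)\mu\,d\xi=\int\Pi_0\big(\chi_j\mP\chi_i-\chi_i\mP\chi_j\big)d\xi+O(\mF).
\]
The last integral vanishes because $A$ is symmetric. The function $Y_{ij}$ is odd, so it has zero average, and $(iii)$ follows.
\end{proof}

\section{Approximate inversion}

In this section $f\in\mathcal Y$ is given. The sign $\approx$ means equality up to a term $Q(\mathsf p)\{\mF(\mathsf p),f\}$, with $Q$ smooth tame and bilinear.

\begin{proposition}\label{approx}
Near $\mathsf p_0$ there is a smooth tame map $(\mathsf p,f)\mapsto(\hat\lm,\hat w)\in\R^\nu\times\mathcal W$, linear in $f$, such that $\pa_\lm\mF[\hat\lm]+\pa_w\mF[\hat w]\approx f$.
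\end{proposition}

The proof is completed at the end of the section.

\subsection{The reduced system}

Let $\sigma_0>0$ be a small number, to be fixed in Lemma \ref{unpert}. We require that $2\sigma_0\le|\omega_i-\omega_j|$ whenever $i\ne j$ and $k_i=k_j$. Then each element of $\Sigma(\sigma_0)$ has a unique representation $\pm\mathbf e_i+m$. Let $\Pi_*$ be the projector on the modes $m$ with $k\cdot m=0$ and $0<|\omega\cdot m|<\sigma_0$, and let $\mathcal Z:=\Pi_*L^2(\T^\nu;\R)$. The unknowns are
\[
(\chi,\beta,r,\hat\lm)\in\mH_{\rm even}\times\mathcal Z^\nu_{\rm even}\times\mathcal Z^\nu_{\rm odd}\times\R^\nu .
\]
Here $\beta$ is the time derivative of the correction of the phases, and $r$ is a counterterm which will turn out to be negligible. Set $\tilde f:=f-\pa_\lm\mF[\hat\lm]$ and, on $K$,
\begin{equation}\label{b}
b:=L^{-1}\tilde f^{\rm n}-\sM(\chi+\beta\cdot S)+\bar b(\xi).
\end{equation}
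The function $\bar b$ is determined by the condition
\begin{equation}\label{mean}
\la\,Tb+h\,\ra=0,\qquad h:=(\mV\chi)^{\rm t}+\tilde f^{\rm t}-\beta\cdot(\pa_\theta w)^{\rm t}.
\end{equation}
Since $\sM$ is symmetric and $\la T\ra>0$, this means that
\begin{equation}\label{bbar}
\bar b=\la T\ra^{-1}\big\la(\sM T)(\chi+\beta\cdot S)-TL^{-1}\tilde f^{\rm n}-h\big\ra .
\end{equation}
Because $\tilde f^{\rm n}$ is odd, it has zero average, and so
\begin{equation}\label{Lb}
Lb+D\chi=\tilde f^{\rm n}-\beta\cdot DS .
\end{equation}
We impose the following equations, for $i=1,\dots,\nu$:
\begin{align}
\mP\chi-\mu b-\sum_jr_j\psi_j\sin\theta_j&=0,\label{E1}\\
\Pi_*\int S_i\,b\,\mu\,d\xi-\pa_t^{-1}\Pi_*\int S_i\,\tilde f^{\rm n}\mu\,d\xi&=0,\label{E2}\\
\Pi_*\int\chi\,\psi_i\sin\theta_i\,d\xi&=0,\label{E3}\\
\int\la\chi\,\psi_i\cos\theta_i\ra\,d\xi&=0.\label{E4}
\end{align}
Moving the terms that contain $f$ to the right, we write this system as
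\[
\mT(\mathsf p)(\chi,\beta,r,\hat\lm)=\mathsf f(\mathsf p)f\ \in\ \mH'_{\rm even}\times\mathcal Z^\nu_{\rm even}\times\mathcal Z^\nu_{\rm odd}\times\R^\nu ,
\]
where $\mathsf f$ is smooth tame with values in the smooth elements.

The family $\mT$ is elementary. Indeed, the only small divisors that act on $\chi$ or $\beta$ appear in $\mu\sM(\chi+\beta\cdot S)$. This term is handled by \eqref{key}, since the extension of $S_i$ belongs to $C^\infty(H^1_0)$. In \eqref{E2} the same term is paired with $S_i$ once more. In \eqref{bbar} the operator $\sM$ falls on the coefficient $T$, so $\bar b\in L^2(K)$ is obtained from $\chi,\nabla\chi,\beta$ by multiplications and an average. The unknown $\hat\lm$ only multiplies smooth tame coefficients.

\subsection{The unperturbed system}

\begin{lemma}\label{unpert}
If $\sigma_0$ is small enough, $\mT(\mathsf p_0)$ is an isomorphism.
\end{lemma}

\begin{proof}
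At $\mathsf p_0$ we have \eqref{base} and
\[
\chi_i=-a_i\psi_i\sin\theta_i,\qquad S_i=-2t_i\cos\theta_i,\qquad t_i:=\frac{a_i\psi_i}{2k_i(\xi-c_i)} .
\]
The functions $w^0$ and $\pa_\lm\mF$ contain only the modes $\pm\mathbf e_i$. Hence \eqref{bbar} contributes $\bar b=-\pa_\xi\la\chi\ra$ to $\mT(\mathsf p_0)$. By the condition on $\sigma_0$, neither $\bar b$ nor $\hat\lm$ contributes to \eqref{E2}. The operator therefore splits into the following blocks, and we show that their inverses are uniformly bounded.

\smallskip

\noindent{\sc The modes with $k\cdot\ell=0$.} For $\ell\ne0$ the block is $\chi\mapsto-(g_0\chi')'$. For $\ell=0$ it is $-(g_0\chi')'+\mu\chi'=-g_0\chi''$. Both are isomorphisms $H^1_0\to H^{-1}$, because $g_0$ is positive and Lipschitz.

\smallskip

\noindent{\sc The modes with $j:=k\cdot\ell\ne0$ and $\ell\notin\Sigma(\sigma_0)$.} The block is $\mR_{j,c_\ell}$. Let $E_1=E(c_\ell)$ and $0\le E_2\le\dots$ be the eigenvalues of $\mR_{0,c_\ell}$, and let $x_n$ be the coordinates in an $N$-orthonormal basis of eigenfunctions. By \eqref{hardy} and Proposition \ref{shear}-$(ii)$, there is $C_0$ such that the squared norm of $H_\ell$ is equivalent to $\sum_n(E_n+C_0+j^2)|x_n|^2$, uniformly in $\ell$. The block acts as $E_n+j^2$. By Proposition \ref{shear}-$(iv)$, the ratios $|E_n+j^2|/(E_n+C_0+j^2)$ are bounded away from zero. This holds for any choice of $\sigma_0$.

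\smallskip

\noindent{\sc The modes $\pm\mathbf e_i$.} Let $\mP^\lm_i\chi:=-(g_\lm\chi')'+k_i^2\chi/g_\lm$, and let $\phi_i^\lm\in H^1_0$ solve $\mP_i^\lm\phi_i^\lm=-g_\lm'\psi_i/(\xi-c_i)$. Then $\phi_i^0=\psi_i$, and \eqref{N} gives
\[
\mF_2(0,\lm,w^0)=Lw_2^0+D\sum_ia_i\phi_i^\lm\cos\theta_i .
\]
Let a dot denote the derivative at $\lm=0$ in the direction $\hat\lm$, and let $x_i$ be the coefficient of $\cos\theta_i$ in $\chi$. The block given by \eqref{E1} and \eqref{E4} is, up to a constant factor,
\[
(x_i,\hat\lm)\mapsto\Big(\mR_{k_i,c_i}x_i+\frac{a_i\mu\,\dot\phi_i}{\xi-c_i},\ \int x_i\psi_i\Big)_{i=1,\dots,\nu}.
\]
It is Fredholm of index zero. Differentiating the equation for $\phi_i^\lm$ gives $\mP_i^0\dot\phi_i=-\dot\mR_{k_i,c_i}\psi_i$. By Proposition \ref{shear}-$(iii)$,
\[
\int\frac{\mu\,\dot\phi_i\,\psi_i}{\xi-c_i}=-\int\dot\phi_i\,\mP_i^0\psi_i=\int\psi_i\,\dot\mR_{k_i,c_i}\psi_i=\hat\lm_i .
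\]
For an element of the kernel, pairing the first component with $\psi_i$ thus gives $\hat\lm=0$. Then $x_i$ is a multiple of $\psi_i$, and the second component gives $x_i=0$.

\smallskip

\noindent{\sc The modes $\pm\mathbf e_i+m$ with $k\cdot m=0$ and $0<|\omega\cdot m|<\sigma_0$.} Put $\sigma:=\omega\cdot m$ and $c_\pm:=c_i\pm\sigma/k_i$. Let $x_\pm$ be the coefficients of $\chi$ at $\pm\mathbf e_i+m$, and let $\hat\beta,\hat r$ be those of $\beta_i,r_i$ at $m$. Up to a constant factor in the last entry, the block given by \eqref{E1}--\eqref{E3} sends $(x_+,x_-,\hat\beta,\hat r)$ to
\[
\mR_{k_i,c_\pm}x_\pm-\frac{\hat\beta\mu t_i}{\xi-c_\pm}\mp\frac{\hat r\psi_i}{2\ii},\qquad
\sum_\pm\int\frac{t_i\,(x_\pm-\hat\beta t_i)}{\xi-c_\pm}\,\mu\,d\xi,\qquad
\int(x_+-x_-)\psi_i .
\]
Since $\mu$ vanishes near $c_i$, this operator is defined and norm continuous for all small real $\sigma$, including $\sigma=0$. It is Fredholm of index zero, so it suffices to show that it is injective at $\sigma=0$. For an element of the kernel, we pair the first two entries with $\psi_i$ and use \eqref{Eprime}:
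\[
\frac{a_i}{2k_i}E'(c_i)\,\hat\beta\pm\frac{\hat r}{2\ii}\|\psi_i\|_{L^2}^2=0\qquad\text{for both signs.}
\]
Hence $\hat\beta=\hat r=0$ and $x_\pm=y_\pm\psi_i$ with $y_\pm\in\C$. The last two entries give $E'(c_i)(y_++y_-)=0$ and $y_+=y_-$. So the kernel is trivial, and the blocks have uniformly bounded inverses if $\sigma_0$ is small. The conditions of reality and parity only relate the block $m$ to the block $-m$, and they are preserved by the inverse.
\end{proof}

By Lemma \ref{inverse}, for $\mathsf p$ near $\mathsf p_0$ the system \eqref{E1}--\eqref{E4} has a solution $(\chi,\beta,r,\hat\lm)$ which is smooth tame in $(\mathsf p,f)$ and linear in $f$. At first we only know that $\chi\in C^\infty(H^1_0)$ and $b\in C^\infty(L^2(K))$. Lemma \ref{reg} applied to \eqref{E1} gives $\chi\in\mA$ and $\mV\chi\in C^\infty(H^1)$. Then \eqref{b} and \eqref{bbar} give $b\in C^\infty(L^\infty(K))$. A second application of Lemma \ref{reg} gives $\mV\chi\in\mA^2$. Therefore $h$ and $b$ belong to $\mA_K$, with smooth tame dependence.

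\subsection{Elimination of the counterterm}

\begin{lemma}\label{counter}
One has $r\approx0$.
\end{lemma}

\begin{proof}
Let $R:=\mP\chi-\mu b=\sum_jr_j\psi_j\sin\theta_j$. The symmetry of $A$ gives
\[
\int\Pi_0(\chi_iR)\,d\xi=\int\Pi_0(\chi\,b_i-\chi_i\,b)\,\mu\,d\xi .
\]
On $K$, using $LS_i=-\chi_i$ and \eqref{Lb},
\[
\pa_t\Pi_0(S_ib)=\Pi_0L(S_ib)=\Pi_0\big(-\chi_ib+\chi\,DS_i+S_i\tilde f^{\rm n}\big)-\sum_j\beta_j\Pi_0(S_i\,DS_j).
\]
Combining the two identities, we obtain
\begin{align*}
\int\Pi_0(\chi_iR)\,d\xi={}&\pa_t\int\Pi_0(S_ib)\,\mu\,d\xi-\int\Pi_0(S_i\tilde f^{\rm n})\,\mu\,d\xi\\
&+\sum_j\beta_jY_{ij}+\int\Pi_0\big(\chi\,(b_i-DS_i)\big)\mu\,d\xi .
\end{align*}
Apply $\Pi_*$. The first two terms on the right cancel by \eqref{E2}, and the last two are $\approx0$ by Lemma \ref{transl}. Hence
\[
\Pi_*\sum_jr_j\int\chi_i\,\psi_j\sin\theta_j\,d\xi\approx0,\qquad i=1,\dots,\nu .
\]
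The left-hand side is an elementary operator on $\mathcal Z^\nu_{\rm odd}$ applied to $r$. At $\mathsf p_0$ this operator is $r_i\mapsto-\frac12a_i\|\psi_i\|^2_{L^2}\,r_i$, by the condition on $\sigma_0$. By Lemma \ref{inverse} it has a smooth tame inverse near $\mathsf p_0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $\eta:=L^{-1}(Tb+h)$. By \eqref{mean}, $L\eta=Tb+h$. The function $b$ is even and $\eta$ is odd. So $\eta\,DX+(0,b/DX_1)$ extends from $K$ to an element $\widehat W\in\mathcal W$. By Lemma \ref{counter},
\[
\mP^{-1}(\mu b)=\chi-\mP^{-1}R\approx\chi ,
\]
and by Lemma \ref{reg} the same holds after applying $\mV$. Recall that $\mG=\e\mF$. Then \eqref{N}, \eqref{T}, \eqref{Lb} and Lemma \ref{transl}-$(ii)$ give
\[
(\pa_w\mF[\widehat W])^{\rm n}\approx\tilde f^{\rm n}-\beta\cdot(\pa_\theta w)^{\rm n},\qquad
(\pa_w\mF[\widehat W])^{\rm t}\approx\tilde f^{\rm t}-\beta\cdot(\pa_\theta w)^{\rm t}.
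\]
That is, $\pa_w\mF[\widehat W]\approx\tilde f-\beta\cdot\pa_\theta w$. Set
\[
\hat w:=\widehat W+\sum_i(\pa_t^{-1}\beta_i)\,\pa_iw .
\]
Since $\pa_t^{-1}\beta_i$ is odd, $\hat w\in\mathcal W$. Lemma \ref{transl}-$(i)$ gives $\pa_w\mF[\hat w]\approx\tilde f=f-\pa_\lm\mF[\hat\lm]$.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm1}}

\noindent{\sc Proof of Theorem \ref{thm2}.}
Take $K$ and $g_\lm$ from Proposition \ref{shear}. The map $\mF:\R\times\R^\nu\times\mathcal W\to\mathcal Y$ is smooth tame near $\mathsf p_0$ and vanishes at $\mathsf p_0$. By Proposition \ref{approx}, Theorem \ref{ham}-$(ii)$ applies with $z=(\lm,w)$. Using a countable basis of neighbourhoods of $(0,w^0)$, we obtain zeros $(\lm_\e,w_\e)$ of $\mF(\e,\cdot)$ for all small $\e$, converging to $(0,w^0)$ as $\e\to0$. Then $\mG(\lm_\e,\e w_\e)=0$, which is \eqref{fronts}. \qed

\bigskip

\noindent{\sc Proof of Theorem \ref{thm1}.}
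We may assume $1<s<3/2$. Let $X$, $u$ and $\Omega$ be given by Theorem \ref{thm2}.

\smallskip

\noindent\emph{The equation.} The map $(\theta,\xi)\mapsto(\theta+kW_1,\,Y_{g_\lm}+W_2)$ is a bi-Lipschitz homeomorphism of $\T^\nu\times I$ onto $\T^\nu\times[0,1]$. Hence $u$ has the form \eqref{ansatz}, and $u$ and $\Omega$ are Lipschitz in $(t,x,y)$. For $\xi\in K$, equation \eqref{fronts} says that $t\mapsto X(t,x+\xi t,\xi)$ is a trajectory of $u$. So the flow of $u$ carries along the curves with label in $K$, and therefore also the regions corresponding to the components of $I\setminus K$. The vorticity is constant on each of these curves and regions. Thus $\pa_t\Omega+u\cdot\nabla\Omega=0$.

It follows that $\pa_tu+u\cdot\nabla u=-\nabla p+(F(t),0)$ with $p$ periodic in $x$. We integrate the first component over the channel. The flux is constant, so $F=0$, and \eqref{euler} holds.

\smallskip

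\noindent\emph{The expansion.} For $W=0$ the second row of $B$ vanishes, and so does $v_2$. By Proposition \ref{lin}, $v_2/\e\to-D\chi^0$ uniformly as $\e\to0$. Let $\bar U:=Y_{g_0}^{-1}$. Since $X\to(x,Y_{g_0})$ uniformly, we obtain \eqref{expansion} with $\Psi_i:=k_i\,\psi_i\circ\bar U$.

\smallskip

\noindent\emph{The distance from $U$.} A priori $J$ is only bounded, so we first compute it on $K$. We differentiate \eqref{fronts} in $\xi$, which can be done on each Fourier coefficient at almost every point of $K$. This gives
\[
L\,\pa_\xi X+DX=B\,\pa_\xi X .
\]
We take components as in Proposition \ref{lin}, with $(\pa_\xi X)^{\rm n}=J$ and $\mG=0$. The result is $LJ=0$ and $L(\pa_\xi X)^{\rm t}+1=TJ$. Therefore $J=1/\la T\ra$ for almost every $\xi\in K$. Since $\mu$ vanishes outside $K$,
\begin{equation}\label{grad}
(\nabla_{x,y}\Omega)\circ X=\mu(\xi)\,\la T\ra\,(-DX_2,DX_1)\qquad\text{a.e.}
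\end{equation}
As $\e\to0$, we have $\mu\to g_0'$ in $H^{s-1}$, and the remaining factor tends to $(0,g_0)$ in the Lipschitz norm, uniformly in time.

We now use the following fact. Let $X_n$ be uniformly bi-Lipschitz homeomorphisms converging uniformly to $X_\infty$, and let $F_n\to F$ in $H^{s-1}$. Then $F_n\circ X_n^{-1}\to F\circ X_\infty^{-1}$ in $H^{s-1}$. Indeed, the Gagliardo seminorm shows that the composition operators are uniformly bounded. By density we may then take $F_n=F$ Lipschitz, and in that case we interpolate between uniform convergence and the Lipschitz bound.

Applied to \eqref{grad}, this fact gives $\sup_t\|\Omega(t)-\bar U'\|_{H^s}\to0$ as $\e\to0$. Applied to $\bar U''=(g_0g_0')\circ Y_{g_0}^{-1}$, it gives $\bar U'\to U'$ in $H^s$ as $g_0\to g_U$ in $H^s$. The flux $\int\xi/g_\lm$ converges in the same limits. Elliptic regularity for the Dirichlet problem then controls the velocity in $H^{s+1}$. We choose first $g_0$ close to $g_U$ and then $\e$ small, and \eqref{close} follows. \qed

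\appendix
\section{Appendix: Cauchy transforms on the gaps}

Here we prove the lemma used in Step 3 of the proof of Proposition \ref{shear}. Let $Z(z):=\int_{\mO}(t-z)^{-1}dt$ for $\im z>0$. This function belongs to the Hardy space $\mathbb H^2$ of the upper half-plane and takes values in the strip $0<\im Z<\pi$. Its boundary values, also denoted by $Z$, are smooth on $\mO$, where $\im Z=\pi$. At a good point $e$, for small $\gamma$, the integral $Z(e)$ converges absolutely and is real.

\begin{lemma}\label{cauchy}
Let $\Theta$ be holomorphic in the strip, and bounded and Lipschitz on its closure. Assume that $\Theta(0)=0$ and that $\im\Theta$ is constant on the line $\im Z=\pi$. Let $J$ be a half-line with a good endpoint $e$, let $\phi\in C_c^\infty(\R;\R)$, and set $h:=\Theta(Z-Z(e))$. Then, as $\gamma\to0$,
\[
\|\phi\mathbf 1_J\im h\|_{H^{s-1}}\to0,\qquad
\sup_{c\in\mO}\big|\mC(\phi\mathbf 1_J\im h)(c)-\pi\phi(c)\mathbf 1_J(c)\re h(c)\big|\to0 .
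\]
\end{lemma}

\begin{proof}
The square of the Gagliardo norm of $\mathbf 1_{\mO}$ is at most the sum of the squares of the norms of the indicators of the intervals that define $\mO$. By the choice of $\tau$ and the definition of a good point, for small $\gamma$,
\[
\|\mathbf 1_{\mO}\|^2_{H^{s-1}}\le C\sum_\ell(\gamma\la\ell\ra^{-\tau})^{3-2s}\to0,\qquad
\int_{\mO}\frac{dt}{(t-e)^2}\le C\gamma\sum_\ell\la\ell\ra^{2\nu+2-\tau}\to0 .
\]
In particular $\|Z\|_{H^{s-1}}\to0$ and $Z(e)\to0$. Write $h=h_0+h_\infty$ with $h_\infty:=\Theta(-Z(e))\to0$. Since $\Theta$ is Lipschitz, $h_0\in\mathbb H^2$ and $\|h_0\|_{H^{s-1}}\le C\|Z\|_{H^{s-1}}$. Multiplication by $\mathbf 1_J$ is bounded on $H^{s-1}$ because $s-1<1/2$. This proves the first claim.

As $h_0\in\mathbb H^2$, we have $\mC(\im h_0)=\pi\re h_0$ almost everywhere. Both sides are continuous on $\mO$, where $\im h_0$ is constant, so the identity holds at every $c\in\mO$. Thus
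\[
\mC(\phi\im h)(c)=\pi\phi(c)\re h_0(c)+\int\frac{\phi(\xi)-\phi(c)}{\xi-c}\im h_0(\xi)\,d\xi+\im h_\infty\,\mC\phi(c).
\]
The difference quotient is bounded in $L^2(d\xi)$ uniformly in $c$. Hence $\mC(\phi\im h)=\pi\phi\re h+o(1)$ uniformly on $\mO$.

It remains to cut at $e$. Let $J'$ be the half-line with endpoint $e$ that does not contain $c$. For $\xi\in J'$ we have $|\xi-c|\ge|\xi-e|$, so
\[
|\mC(\phi\mathbf 1_{J'}\im h)(c)|\le C\|\phi\|_{L^2}\Big\|\frac{Z(\xi)-Z(e)}{\xi-e}\Big\|_{L^2}.
\]
The last quotient is the boundary value of the Cauchy integral of $\mathbf 1_{\mO}(t)/(t-e)$, and so it tends to zero in $L^2$. If $c\notin J$, then $J'=J$ and the second claim follows. If $c\in J$, we write $\mathbf 1_J=1-\mathbf 1_{J'}$ and use the previous paragraph.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BM} P. Baldi, R. Montalto, \emph{Quasi-periodic incompressible Euler flows in 3D}, Adv. Math. 384 (2021).

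\bibitem{BeM} J. Bedrossian, N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BB} M. Berti, P. Bolle, \emph{A Nash--Moser approach to KAM theory}, Fields Inst. Commun. 75 (2015).

\bibitem{BHM} M. Berti, Z. Hassainia, N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023).

\bibitem{CL} \'A. Castro, D. Lear, \emph{Traveling waves near Couette flow for the 2D Euler equation}, Comm. Math. Phys. 400 (2023).

\bibitem{CF} N. Crouseilles, E. Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, Asymptot. Anal. 81 (2013).

\bibitem{DE} T. D. Drivas, T. M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. 10 (2023).

\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, \emph{Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher}, J. Differential Equations 354 (2023).

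\bibitem{FGMP} R. Feola, F. Giuliani, R. Montalto, M. Procesi, \emph{Reducibility of first order linear operators on tori via Moser's theorem}, J. Funct. Anal. 276 (2019).

\bibitem{FMM} L. Franzoi, N. Masmoudi, R. Montalto, \emph{Space quasi-periodic steady Euler flows close to the inviscid Couette flow}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{FR} L. Franzoi, E. Roulley, \emph{Quasi-periodic traveling electron layers}, arXiv:2605.25885.

\bibitem{H} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem{HHR} Z. Hassainia, T. Hmidi, E. Roulley, \emph{Invariant KAM tori around annular vortex patches for 2D Euler equations}, Comm. Math. Phys. 405 (2024).

\bibitem{IJ} A. D. Ionescu, H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).

\bibitem{LZ} Z. Lin, C. Zeng, \emph{Inviscid dynamical structures near Couette flow}, Arch. Ration. Mech. Anal. 200 (2011).

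\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, \emph{KAM theory without action-angle variables}, Nonlinearity 18 (2005).

\bibitem{MZ} N. Masmoudi, W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).

\bibitem{P} Ch. Pommerenke, \emph{\"Uber die analytische Kapazit\"at}, Arch. Math. 11 (1960).

\bibitem{SZ} D. Sinambela, W. Zhao, \emph{The transition to instability for stable shear flows in inviscid fluids}, arXiv preprint (2023).

\bibitem{Z} E. Zehnder, \emph{Generalized implicit function theorems with applications to some small divisor problems, I and II}, Comm. Pure Appl. Math. 28 (1975) and 29 (1976).

\end{thebibliography}

\end{document}
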